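# An area-minimizing branch point with logarithmic decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a four-dimensional area-minimizing integral current in Euclidean $\mathbb R^8$ with one interior singular point. Its tangent cone there is a plane of multiplicity two, and its excess at scale $r$ is comparable to $1/|\log r|$. Thus flat singular points of singularity degree one exist, and power decay to the tangent plane can fail at a branch point.

## 1. Introduction

A singular point of an $m$-dimensional area-minimizing integral current $T$ is *flat*, or a *branch point*, if some tangent cone there is a plane with multiplicity. Place the point at the origin and let
$$\mathbf E(T,r)=\min_\pi\ r^{-m}\int_{B_r}|\vec T-\vec\pi|^2\,d\|T\|,$$
where $\pi$ ranges over oriented $m$-planes. Must $\mathbf E(T,r)$ decay like a positive power of $r$? The lack of such an estimate is a central difficulty in Almgren's regularity theory [2].

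**Previous results.**

- For $m=2$ the answer is yes, by White [12].
- De Lellis and Skorobogatova [5] attach a *singularity degree* $\mathrm I\ge1$ to each flat singular point. They prove that if $\mathrm I>1$, then $T$ converges to a unique tangent plane at a power rate.
- De Lellis, Minter and Skorobogatova [4], and independently Krummel and Wickramasekera [8], prove that the slowly decaying branch points form an $\mathcal H^{m-2}$-null set. These theorems do not decide whether that set can be nonempty. To my knowledge no example was known.
- Logarithmic convergence is known for *multiplicity-one cones with smooth link*, the setting of Simon's theorem [11]. Adams and Simon [1] constructed minimal examples. Chen and Lien [3] recently constructed special Lagrangian examples of dimensions 8 and 9. These singularities are not branch points.

We show that the answer is no. Write points of $\mathbb C^4$ as $x=(z_1,z_2,w_1,w_2)$, with $z_i=r_ie^{i\theta_i}$.

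**Theorem 1.** *There are $R>0$ and a function $g(r_1,r_2)$, with $e^{2g}\asymp|\log(r_1+r_2)|^{-1}$, such that*
$$M=\{(\zeta_1^2,\ \zeta_2^2,\ e^{g}\zeta_1\zeta_2,\ e^{g}\zeta_1\bar\zeta_2):\ \zeta\ne0\}\tag{1}$$
*is an embedded real-analytic submanifold of $B_R\setminus\{0\}$, and the current $T=[\![M\cap B_R]\!]$ has the following properties.*

1. *$T$ has no boundary in $B_R$ and is area-minimizing in $\mathbb R^8$.*
2. *The origin is its only interior singular point. The unique tangent cone there is $2[\![\{w=0\}]\!]$.*
3. *$\mathbf E(T,r)\asymp|\log r|^{-1}$ as $r\to0$. In particular, the singularity degree is exactly $1$.*

Products with Euclidean spaces and linear inclusions give flat singular points of degree one in every dimension $\ge4$ and codimension $\ge4$. Dimension three, and codimensions two and three, are not settled here.

**Method.** Part of the argument parallels Moore's work on conically singular complex surfaces [9, §§3.6, 4.1]. She expresses the deformation operator through $\bar\partial$ and integrates by parts to force deformations to be holomorphic. She finds the critical weights by separating the Hopf direction of a complex cone from its projective link.

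We work with two incompatible complex structures at once. If $e^g$ is a constant $\epsilon$, then (1) is a cone $C_\epsilon$ that projects to two quadric cones, $w_1^2=\epsilon^2z_1z_2$ and $w_2^2=\epsilon^2z_1\bar z_2$. The incompatibility costs area of order $\epsilon^4$, which makes $\epsilon$ decay logarithmically (§2). In §§3–4 we turn a related integration by parts into a pointwise inequality for all 4-planes. In §§5–6 we use it to calibrate $M$.

The symbols $\lesssim$, $\asymp$, $O(\cdot)$, $c$ and $C$ involve constants independent of $\epsilon$, the point and the plane under consideration.

## 2. The minimal submanifold

Put $\sigma=r_1+r_2$, $t=-\log\sigma$ and $g_0=-\frac12\log t$. In this section $\epsilon=t^{-1/2}$ and $\delta=\min(r_1,r_2)/\sigma+\epsilon^2$.

**Proposition 2.** *There are $\alpha\in(0,\frac14]$ and a function $g=g_0+O(1)$, defined for large $t$, for which (1) is an embedded real-analytic minimal submanifold. On $M$, the function $g$ is smooth and $\zeta$ is a smooth local coordinate. The oscillation of $g$ over a unit interval of $t$ is $O(\epsilon^2)$. For $r_1\le r_2$, and symmetrically for $r_2\le r_1$,*
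$$\sqrt{r_1/(\sigma\delta)}\,|\partial_1g|+|\partial_2g|\lesssim\epsilon^{2\alpha}/\sigma.\tag{2}$$

*Proof.* **Step 1: the equation.** The set (1) is invariant under the linear isometries induced by rotating or conjugating either $\zeta_i$. The two conjugations fix exactly the real 3-space $\{(r_1,r_2,s/\sqrt2,s/\sqrt2)\}$, so along this space the mean curvature vector lies in it. The torus orbits meet it orthogonally and have area proportional to $V=\prod_i(4r_i^2+s^2)^{1/2}$. Hence, where $r_1r_2>0$, $M$ is minimal if and only if $s=\sqrt{2r_1r_2}\,e^g$ is critical for $\int V\sqrt{1+|\nabla s|^2}$.

Set
$$k_i=\frac{s^2}{4r_i^2},\qquad q_i=1+2r_i\partial_ig,\qquad \Lambda=1+k_1q_1^2+k_2q_2^2,\qquad a^{ij}=I_{ij}-\frac{\sqrt{k_ik_j}\,q_iq_j}{\Lambda}.$$
Then $\partial_is=\sqrt{k_i}\,q_i$ and $k_1k_2=e^{4g}/4$. The Euler–Lagrange equation is
$$s\,a^{ij}\partial_{ij}s=\sum_i \frac{k_i(1-2q_i)}{1+k_i}.$$
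Substituting $s\,\partial_{ij}s=\partial_is\,\partial_js+s^2\partial_{ij}g-2k_iI_{ij}$ gives
$$\mathcal Lg:=a^{ij}\partial_{ij}g+\sum_i\frac{b_i}{r_i}\partial_ig=\frac{c_*e^{2g}}{8r_1r_2\Lambda},\tag{3}$$
where
$$b_i=\frac{q_i+3+2k_i(q_i^2+q_i+1)}{2(1+k_i)(1+k_iq_i^2)},\qquad c_*=2q_1^2+2q_2^2+\frac{q_2^2(q_1^2-2)}{1+k_1q_1^2}+\frac{q_1^2(q_2^2-2)}{1+k_2q_2^2}.$$

Suppose that $|q_i-1|\le\tau$, for a small absolute constant $\tau$, and that $e^g$ is small. Then
$$1\le c_*\le5,\qquad 1.9\le(1+k_i)b_i\le3.1,\qquad 0.9\le(1+k_i)a^{ii}\le1.1,$$
and $\Lambda\asymp(1+k_1)(1+k_2)$. Put $\Xi=\sigma\sum b_i/r_i$. Since $r_1(1+k_1)=r_1+e^{2g}r_2/2$, we have $\Xi\ge3.8$, and the right side of (3) is $\asymp e^{2g}\Xi/\sigma^2$. Since $0\le\sum a^{ij}\le2$, we also have
$$\mathcal Lg_0\asymp\frac{\Xi}{t\sigma^2},\qquad \mathcal L\big(-\log(r_1r_2)\big)<0.\tag{4}$$
All these constants are absolute.

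**Step 2: a truncated equation.** In the coefficients and the right side of (3), truncate $q_i$ to $[1-\tau,1+\tau]$ and $g$ to $[g_0-K,g_0+K]$. Take $K$ large, and then $t_*$ large.

Exhaust $\{r_1,r_2>0,\ t>t_*\}$ by relatively compact convex domains. On each, the truncated equation is uniformly elliptic, has locally Lipschitz coefficients, and has at most linear growth in the gradient. In two variables such an equation has a classical solution with boundary values $g_0$ [6, Theorem 12.5].

By (4), $g-g_0$ has no interior maximum above $K$ and no interior minimum below $-K$. Interior $C^{1,\beta}$ estimates [6, Theorem 12.4] and Schauder estimates give a limit solution with $|g-g_0|\le K$. From now on $\mathcal L$ is the linear operator with the coefficients of this solution.

**Step 3: oscillation.** The second inequality in (4) lets us apply the maximum principle without boundary conditions on the axes.

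Dilate so that a given axis point is $(0,1)$. Let $\mathcal B_l=\{0<r_1<l,\ |r_2-1|<l\}$, for $\epsilon^2\le l\le1/100$. On $\mathcal B_{4l}$,
$$b_1/r_1\asymp(r_1+\epsilon^2)^{-1},\qquad b_2/r_2\lesssim1,\qquad 0\le\mathcal Lg\lesssim\epsilon^2(r_1+\epsilon^2)^{-1}.$$
We claim that if $u=\pm g+\text{const}$ is nonnegative on $\mathcal B_{4l}$, then
$$\inf_{\mathcal B_l}u\ge c\,u(l,1)-C\epsilon^2l.\tag{5}$$
For a small fixed $a>0$, the function
$$\varphi=\frac12\Big(1+\frac{r_1}{al}\Big)-\frac{(r_2-1)^2}{4l^2}$$
satisfies $\mathcal L\varphi\ge0$ on the strip $\{r_1<al,\ |r_2-1|<2l\}$. Where $r_1\ge al/2$ the operator is uniformly elliptic. The Harnack inequality [6, §§9.7–9.8] therefore gives
$$u\ge u_0:=\big(c\,u(l,1)-C\epsilon^2l\big)_+\quad\text{on }\{al\le r_1\le l,\ |r_2-1|\le2l\}.$$
Comparison on the strip gives $u\ge u_0\varphi-C\epsilon^2(l-r_1)$. This proves (5).

Let $g^+(t)$ and $g^-(t)$ be the supremum and infimum of $g$ on a level set of $t$. The function $g$ is a subsolution bounded above. For large $C$, the function $g-Cg_0$ is a supersolution bounded below. Hence $g^-(t)-C/t\le g\le g^+(t)$ between the levels $t$ and $t+2$. The interior Harnack inequality and (5) now give
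$$(g^+-g^-)(t+1)\le(1-c)(g^+-g^-)(t)+C/t.$$
This proves the $O(\epsilon^2)$ oscillation bound.

Inequality (5) also gives $\operatorname{osc}_{\mathcal B_l}g\le(1-c)\operatorname{osc}_{\mathcal B_{4l}}g+C\epsilon^2l$. By iteration, for some $\alpha\in(0,\frac14]$,
$$\operatorname{osc}_{\mathcal B_l}g\lesssim\epsilon^2l^\alpha\qquad(l\ge\epsilon^2).\tag{6}$$

**Step 4: the gradient.** Where $r_1\ge c\epsilon^2$, interior estimates and (6) give $|\nabla g|\lesssim\epsilon^2\delta^{\alpha-1}\le\epsilon^{2\alpha}$.

Closer to the axis, let $\epsilon_*$ be a nearby value of $e^g$ and substitute $r_1=\ell^2/(2\epsilon_*^2)$. For $\ell$ and $|r_2-1|$ at most $c\epsilon^2$, the quantity $k_1$ is large, and the equation becomes
$$(1+o_1)g_{\ell\ell}+(5+o_2)\frac{g_\ell}{\ell}+(1+o_3)g_{22}+o_4\,g_{\ell2}+O(1)g_2=O(1).$$
The functions $o_j$ are as small as we wish if $\tau$, $c$ and $\epsilon$ are small.

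Regard $\ell$ as the radius in $\mathbb R^6$. The leading coefficients are then uniformly close to those of the Laplacian on $\mathbb R^7$. Since $g$ is bounded and the axis has codimension six, interior estimates on dyadic shells show that $g\in W^{2,2}$ across the axis. The Calderón–Zygmund estimates, by perturbation from the Laplacian, then give $g\in W^{2,8}\subset C^{1,1/8}$. Using (6), they also give $|g_\ell|+|g_2|\lesssim\epsilon^{2\alpha}$. This proves (2).

By (2), the truncation is inactive for large $t$. Formula (1) defines a $C^{1,1/8}$ embedding of a punctured neighbourhood of $0$ in $\mathbb C^2/\pm1$. It is minimal off a set of codimension two, hence stationary, hence analytic [10].

Near a point with $z_1=0$, $M$ is an analytic graph over $(w_1,z_2)$. Rotational symmetry makes $z_1$ divisible by $w_1^2$. So $e^{-2g}=z_1z_2/w_1^2$ is smooth, and $\zeta$ is a smooth coordinate. The other axis is treated in the same way. ∎

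## 3. A constant calibration and its defect

For a complex 1-form $a$, write $e_a=\frac i2a\wedge\bar a$. Let $e_1,\dots,e_4$ correspond to $dz_1,dz_2,dw_1,dw_2$, and give these four 1-forms Hermitian norm one. Put $\omega_1=e_1+e_3+e_4$ and
$$\phi=e_1\wedge e_2+(e_1+e_2)\wedge e_3+(e_2-e_1)\wedge e_4=e_2\wedge\omega_1+e_1\wedge(e_3-e_4).$$
The following splitting lemma is standard; compare the canonical forms in [7].

**Lemma 3.** *Let $e$ be the area form of a 2-plane. Let $\Omega$ be a 2-form and $\Omega'$ a 4-form on its orthogonal complement, both of comass at most one. Then $e\wedge\Omega+\Omega'$ has comass at most one.*

*Proof.* Any 4-plane has an orthonormal basis
$$\cos a\,f_1+\sin a\,g_1,\quad \cos b\,f_2+\sin b\,g_2,\quad g_3,\quad g_4,$$
with unit vectors $f_i$ in the 2-plane and $g_j$ in its complement. The form takes a value at most $|\cos a\cos b|+|\sin a\sin b|\le1$. ∎

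Thus $\phi$ is a calibration. Fix a unit simple 4-vector $\xi$, and put $D=1-\phi(\xi)\ge0$. Define the complex spans
$$V_0=\langle dz_1,dz_2,dw_1\rangle,\qquad V_1=\langle dz_1,dw_1,dw_2\rangle.$$

**Lemma 4.** *Suppose that $V=V_0$ and $b\in V_0$, or that $V=V_1$ and $b=dz_2$. Then*
$$[a,b]^2:=(e_a\wedge e_b)(\xi)+|a\wedge b|^2D$$
*defines a seminorm in $a\in V$. For $a,a'\in V$, the values of $a\wedge a'\wedge e_b$ and $a\wedge\overline{a'}\wedge e_b$ on $\xi$ have modulus at most $2[a,b][a',b]$.*

*Proof.* We may assume $|b|=1$ and $a,a'\perp b$. Let $W$ be the complex subspace dual to $V\cap b^\perp$, with Kähler form $\omega$. Let $\xi'$ be the projection to $W$ of the simple 2-vector $\xi\llcorner e_b$.

If $\Omega$ is a 2-form on $W$ of comass one, then $\phi+e_b\wedge(\Omega-\omega)$ has comass at most one. For $V_1$ this is Lemma 3. For $V_0$, apply Lemma 3 first to $e_b\wedge\Omega+\omega^2/2$, and then to the $w_2$-plane. It follows that $D\ge|\xi'|-\omega(\xi')$.

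Write $\xi'=|\xi'|\,u\wedge u'$ with $u,u'$ orthonormal. Then
$$\tfrac12|\xi'|\big(|a(u)|^2+|a(u')|^2\big)=e_a(\xi')+\tfrac12|\xi'|\,|a(u'-Ju)|^2\le[a,b]^2.\tag{7}$$
So the Hermitian form $[\cdot,b]^2$ is nonnegative. The last assertion follows from (7) and Cauchy–Schwarz. ∎

Any complex 1-form can be written as $a=a'+\overline{a''}$ modulo $dz_2,d\bar z_2$, with $a',a''\in V_1$. Put $|a|_1=[a',dz_2]+[a'',dz_2]$. Then
$$|(a\wedge b\wedge e_2)(\xi)|\le2|a|_1|b|_1.\tag{8}$$

We use two symmetries:
$$x\mapsto(z_2,z_1,w_1,\bar w_2),\qquad x\mapsto(z_1,\bar z_2,w_2,w_1).$$
The first preserves $\phi$. It carries $|\cdot|_1$ to a seminorm $|\cdot|_2$, for which (8) holds with $e_1$ in place of $e_2$. The second changes the sign of $\phi$. Combined with $\xi\mapsto-\xi$, it preserves $D$ and both seminorms. We include this sign when transforming 3-forms by the second symmetry.

## 4. A coercive inequality

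In this section $\epsilon>0$ is a small constant and $\gamma=\alpha/4$. Put $v=w/\epsilon$, $\rho^2=|z|^2+|v|^2$, and
$$P_1=v_1^2-z_1z_2,\quad P_2=v_2^2-z_1\bar z_2,\quad Q_1=v_1-e^{i\theta_2}v_2,\quad Q_2=v_1-e^{i\theta_1}\bar v_2.$$
These four functions vanish on $C_\epsilon$. Write $P=(P_1,P_2)$, and from now on let
$$\mathfrak a=\big(|z_1z_2|^2+\epsilon^4|z|^4\big)^{1/2},\qquad\delta=\mathfrak a+|v|^2.$$

We work at points with $z\ne0$. All 3-forms below scale with weight four under dilations, so **we state pointwise estimates after dilating to $\rho=1$**. Then $\epsilon^2\le\delta\le2$, $|P_j|\le\delta$, and $\delta\asymp\min(r_1,r_2)+|v|^2+\epsilon^2$.

Define
$$\lambda=|dz_1|_1=|dz_2|_2,\quad \mu_i^2=|dv_1|_i^2+|dv_2|_i^2,\quad \mu^2=\mu_1^2+\mu_2^2,\quad \Gamma=\lambda^2+\delta\mu^2.$$
The definitions give
$$\lambda^2=(e_1\wedge e_2)(\xi)+D,\qquad\epsilon^2\mu^2=1-(e_1\wedge e_2)(\xi)+3D.\tag{9}$$
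In particular $\Gamma\ge1$ and $\lambda+\epsilon\mu\lesssim1$.

For a constant $\eta\in(0,\frac14)$, let $\mathbf 1_1$ and $\mathbf 1_2$ be the indicator functions of $\{r_2\ge\eta\}$ and $\{r_1\ge\eta\}$. Set
$$G=\epsilon^{-2}D+\sum_{i,j}|dP_j|_i^2+(r_1\mu_1-r_2\mu_2)^2,\qquad U=\sum_i\mathbf 1_i|dQ_i|_i^2,$$
$$N^2=\frac{|P|^2}{\delta^2}+\sum_i\mathbf 1_i\frac{|Q_i|^2}{\delta},\qquad Z=\delta^\gamma N^2\Gamma,\qquad S=G+U+Z.$$
The quantity $N$ measures a scaled distance from $C_\epsilon$.

We need four 3-forms. On the space with coordinates $y=(z_1,z_2,v_1)$, let
$$\vartheta=\partial\log|y|^2,\qquad \varpi=\tfrac i2\partial\bar\partial\log|y|^2.$$
The form $e_\vartheta$ measures the radial and Hopf directions, and $\varpi$ is the Fubini–Study form. Put $\varrho^4=|z|^4+|P|^2$, so that $\varrho\asymp\rho$. Define
$$\begin{aligned}
\chi^H&=\operatorname{Re}(\tfrac i2P_1\,d\bar P_1)\wedge(K\varpi+e_\vartheta),\\
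\chi^Q&=f(r_2/\rho)^2\operatorname{Re}(\tfrac i2Q_1\,d\bar Q_1)\wedge e_2,\\
\chi^A&=\varrho^{-6}\operatorname{Im}(P_1\bar P_2\bar z_2^2)\,r_2\,dr_2\wedge e_1,\\
\chi^C&=\varrho^{-2-2\gamma}|P|^2\operatorname{Re}(\tfrac i2\bar\partial\delta^\gamma)\wedge e_2.
\end{aligned}$$
Here $K>1$ is a new constant, and $f$ is a smooth cutoff that vanishes near $0$ and equals $1$ on $[\eta,\infty)$.

Call a 3-form *admissible* if it is a nonnegative linear combination of these forms and their images under the symmetries. The coefficients, $K$ and $f$ must be independent of $\epsilon$.

**Proposition 5.** *There are $\eta$, $C$ and an admissible form $\chi_\epsilon$ such that, for all small $\epsilon$ and all $\xi$,*
$$S\le C\epsilon^{-2}D+d\chi_\epsilon(\xi).$$

*Proof.* Write $A\preceq B$ if $A\le B+C\epsilon^{-2}D+d\chi(\xi)$ for some constant $C$ and some admissible $\chi$. This relation is additive and transitive. We first prove $Z\preceq C(G+U)$, and then $G+U\preceq\nu Z$ for every $\nu>0$.

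**Step 1: the functions $Q_i$.** Put $u=e^{i\theta_2}v_2$ and $P'=e^{2i\theta_2}P_2=u^2-z_1z_2$. Modulo $dz_2,d\bar z_2$, we have $du=dv_1-dQ_1$ and
$$z_2Q_1\,dz_1=u\,dP_1-v_1\,dP'-2uv_1\,dQ_1,\qquad 2Q_1\,dv_1=dP_1-dP'-2u\,dQ_1.$$
Since $|v|^2\le\delta$, these identities give
$$|Q_1|^2\big(r_2^2\lambda^2/\delta+\mu_1^2\big)\lesssim G+|dQ_1|_1^2.\tag{10}$$
Also $r_2\mu_2\le r_1\mu_1+\sqrt G$. By symmetry,
$$\sum_i\mathbf 1_i|Q_i|^2\,\Gamma/\delta\le C(\eta)(G+U).\tag{11}$$

**Step 2: the two complex structures.** Regard the coefficient of $\chi^A$ as a function of $z$ and $P$. Differentiating, and using $2\operatorname{Re}(P_1\overline{P'})=|P|^2-|P_1-P'|^2$, gives
$$d\chi^A(\xi)=\varrho^{-6}r_2^2\big(|P|^2-|P_1-P'|^2\big)(\lambda^2-D)+O\big(r_2^3|P|\lambda\sqrt G\big).$$
Now $P_1-P'=(v_1+u)Q_1$. Where $r_2\ge\eta$, (10) bounds $r_2^2|P_1-P'|^2\lambda^2$ by $C(G+U)$. Elsewhere this term is at most $2\eta^2|P|^2\lambda^2$. By symmetry,
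$$|z|^2|P|^2\lambda^2\preceq C\big(G+U+\eta^2|P|^2\lambda^2\big),\tag{12}$$
with $C$ independent of $\eta$.

**Step 3: a Hardy inequality.** If $\log F$ is plurisubharmonic and $0<s\le1$, then
$$i\partial\bar\partial F^s\ge s^2F^{s-1}\,i\partial\bar\partial F,\qquad i\partial F^s\wedge\bar\partial F^s\le F^s\,i\partial\bar\partial F^s.$$
This applies to $\mathfrak a^2$, which is a sum of squared moduli of holomorphic functions. It also applies to $\delta$, since sums preserve logarithmic plurisubharmonicity. In particular,
$$r_2^2/(4\mathfrak a)\le\partial_{z_1}\partial_{\bar z_1}\mathfrak a\lesssim|z|^2/\mathfrak a\le\epsilon^{-2}.$$

On a slice $z_2=\text{const}$, write $\frac i2\partial\bar\partial\delta^\gamma=\sum e_{a_k}$, and put $H_1=\sum|a_k|_1^2$. This quantity is linear and monotone in the $(1,1)$-form. Hence
$$H_1\ge\gamma^2\delta^{\gamma-1}\Big(\frac{r_2^2}{4\mathfrak a}\lambda^2+\mu_1^2\Big),\qquad|\partial\delta^\gamma|_1^2\le\delta^\gamma H_1.$$
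Moreover $|P|^2\sum|a_k|^2\lesssim\epsilon^{-2}$, and
$$\big|d(\varrho^{-2-2\gamma}|P|^2)\big|_1\lesssim|P|\big(\sqrt G+|z||P|\lambda\big).$$
By (8) and Young's inequality,
$$d\chi^C(\xi)\ge c|P|^2H_1-C\big(G+|z|^2|P|^2\lambda^2\big).$$
Add the symmetric estimate. Since $|z|^2/\mathfrak a\gtrsim1/\delta$, we get
$$\delta^{\gamma-2}|P|^2\Gamma\preceq C\big(G+|z|^2|P|^2\lambda^2\big).$$
Insert (12), and fix $\eta$ so small that its last term is absorbed. Together with (11), this proves
$$Z\preceq C(G+U).\tag{13}$$

**Step 4: the Hopf splitting.** Direct calculation gives
$$\varpi+e_\vartheta=|y|^{-2}\sum_k e_{dy_k},\qquad de_\vartheta=-(\vartheta+\bar\vartheta)\wedge\varpi.$$
Therefore
$$d\chi^H=e_{dP_1}\wedge\Big(|y|^{-2}\sum_k e_{dy_k}+(K-1)\varpi\Big)+\operatorname{Re}(\tfrac i2P_1\,d\bar P_1)\wedge(\vartheta+\bar\vartheta)\wedge\varpi.$$

Write $\varpi=e_{b_1}+e_{b_2}$, where the $b_k$ are combinations of the $dy_j$ with coefficients $O(1/|y|)$. By Lemma 4, the last term has modulus at most $C|P_1|\sum[dP_1,b_k][\vartheta,b_k]$ on $\xi$. Also $[\vartheta,b_k]\lesssim|y|^{-2}(\lambda+\mu)$.

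We have $|P_1|/|y|^2\lesssim|P|$, because $|P_2|\ge\frac12$ when $|y|\le\frac12$. Finally $|dy_j\wedge dy_k|\le\epsilon^{-1}$. So
$$d\chi^H(\xi)\ge\sum_k[dP_1,dy_k]^2-\frac{C}{K-1}|P|^2(\lambda^2+\mu^2)-C(K)\epsilon^{-2}D.$$

The first two terms of the sum are $|dP_1|_2^2$ and $|dP_1|_1^2$. Since $dP_1\wedge dv_1=-(z_2dz_1+z_1dz_2)\wedge dv_1$, the third is at least $(r_1|dv_1|_1-r_2|dv_1|_2)^2$. Add the corresponding estimate for $P_2$, and note that $|P|^2(\lambda^2+\mu^2)\lesssim Z$. Taking $K$ large gives
$$G\preceq\nu Z\qquad\text{for every }\nu>0.\tag{14}$$

**Step 5: the term $U$.** Choose $f$ with $|sf'(s)|\le\nu$. Then $|d(f(r_2/\rho))|_1\lesssim\nu(\lambda+\mu_1)$, and so
$$d\chi^Q(\xi)\ge\tfrac12f^2|dQ_1|_1^2-C\nu^2\mathbf 1_{\{f'\ne0\}}|Q_1|^2(\lambda^2+\mu_1^2)-C\epsilon^{-2}D.$$
For small $\epsilon$, the set $\{f'\neq0\}$ lies in $\{\epsilon^2\le r_2\le\eta\}$. We claim that on this larger set
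$$|Q_1|^2\lesssim\delta N^2,\qquad\mu_1^2\lesssim G+\delta^2\mu^2.$$

If $r_1<\eta$, both claims hold because $\delta,|P|\gtrsim1$. Suppose $r_1\ge\eta$. The second claim then follows from $r_1\mu_1\le r_2\mu_2+\sqrt G$. For the first, choose square roots $\zeta_i$ of $z_i$ with $|v_1-\zeta_1\zeta_2|\le|v_1+\zeta_1\zeta_2|$. Then
$$|Q_1|\le2|v_1-\zeta_1\zeta_2|+|Q_2|\le\frac{2|P_1|}{(|v_1|^2+r_1r_2)^{1/2}}+|Q_2|.$$
We also have $\delta\lesssim|v_1|^2+r_1r_2+|Q_2|^2$. If $|Q_2|^2\le|v_1|^2+r_1r_2$, the display proves the claim. Otherwise $N\gtrsim1$, and the claim is immediate.

It follows that $U\preceq C\nu^2(G+Z)$. With (13) and (14), and $\nu$ small, we obtain $Z\preceq\frac12Z$. Hence $Z\preceq0$, and then $S\preceq0$. ∎

Consequently, for every sufficiently small fixed $c_0>0$, the closed form $\Phi_\epsilon=\phi-c_0\epsilon^2d\chi_\epsilon$ satisfies
$$1-\Phi_\epsilon(\xi)\ge c_0\epsilon^2S.\tag{15}$$

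## 5. Letting $\epsilon$ vary

Mollify $g(r,r)$ at unit scale in the variable $\log r$, and call the result $\log\bar\epsilon(r)$. Write $\bar\epsilon(x)=\bar\epsilon(|x|)$. By Proposition 2,
$$|g-\log\bar\epsilon|\lesssim\bar\epsilon^2\ \text{ on }M,\qquad|\nabla^k\log\bar\epsilon|\le C_k\,\bar\epsilon^2|x|^{-k}\quad(k\ge1).$$
Define the closed form
$$\Phi=\phi-c_0\,d\big(\epsilon^2\chi_\epsilon|_{\epsilon=\bar\epsilon(x)}\big).$$
At a point $x$, with $\epsilon=\bar\epsilon(x)$,
$$\Phi=\Phi_\epsilon-c_0\,d\log\bar\epsilon\wedge\epsilon\,\partial_\epsilon(\epsilon^2\chi_\epsilon).\tag{16}$$
The derivative $\partial_\epsilon$ is taken at fixed $(z,w)$.

Normalize $\rho=1$. Then $|x|\ge\epsilon$, so $|d\log\bar\epsilon|\lesssim\epsilon$. In the coframe formed by $dz,dv$ and their conjugates, $\epsilon\,\partial_\epsilon(\epsilon^2\chi_\epsilon)$ has coefficients $O(\epsilon^2\delta)$. Each of its terms has at most two factors $dv$ or $d\bar v$.

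For $\chi^H,\chi^A,\chi^C$, the coefficient bound follows because $P$, $\epsilon\partial_\epsilon P$ and $\epsilon\partial_\epsilon\delta$ are $O(\delta)$. In $\epsilon^2\chi^Q$ only the cutoff depends on $\epsilon$, and $\delta\gtrsim1$ where $f'\ne0$.

By (9), the restriction of $dv$ to the plane of $\xi$ has norm $O(\mu)$. The last term of (16) is therefore $O(\epsilon^3\Gamma)$ on $\xi$. So
$$1-\Phi(\xi)\ge\epsilon^2(c_0S-C\epsilon\Gamma).\tag{17}$$

Since $S\ge\epsilon^{2\gamma}N^2\Gamma$, we conclude that **for each $c>0$, the form $\Phi$ has comass at most one on $\{N\ge c\}$ near the origin**.

## 6. Correcting the form near $M$

### 6.1. Scaled coordinates and a tube

Orient $M$ by the coordinate $\zeta$. Fix $p\in M$ with $r_1\le r_2$; the other case is symmetric.

In this section $\epsilon=e^{g(p)}$, so that $p\in C_\epsilon$. The quantities $S,N,\Gamma$ at nearby points are still computed with $\bar\epsilon=\epsilon(1+O(\epsilon^2))$. Dilate so that $\rho(p)=1$, and set
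$$\delta=\delta(p),\qquad h=\epsilon\sqrt\delta,\qquad\kappa=\epsilon/\sqrt\delta\le1.$$
Then $r_2\ge\frac12$ at $p$. The *scaled coordinates* are
$$\hat z_1=z_1/\delta,\qquad\hat z_2=(z_2-z_2(p))/\sqrt\delta,\qquad\hat w=w/h.$$

On a scaled ball of small fixed radius about $p$, the cone $C_\epsilon$ is given by
$$\hat w_1^2-\hat z_1z_2=0,\qquad\hat w_1-e^{i\theta_2}\hat w_2=0.$$
These functions are $P_1/\delta$ and $Q_1/\sqrt\delta$. They have bounded derivatives of every order and uniformly independent differentials.

The submanifold $M$ is obtained from $C_\epsilon$ by multiplying $w$ by $e^{g-g(p)}$. By Proposition 2, in scaled coordinates this perturbation has size $O(\epsilon^2)$ and gradient $O(\sqrt\delta\,\epsilon^{2\alpha})$. Along the slices $z_2=\text{const}$ its gradient is $O(\delta\epsilon^{2\alpha})$, because $r_1$ has scaled gradient $O(\sqrt{r_1\delta})$ there.

Let $f_1$ be a fixed smooth function of $r_1/(e^{2g}r_2)$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define
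$$\mathcal N_p=\Big\{dz_2=0,\quad(1-f_1)\,dw_1+f_1\frac{w_1}{2z_1}\,dz_1=0\Big\}.$$
Either $\mathcal N=\{dz=0\}$ near $p$, or $\kappa\asymp1$. With the symmetric definition for $r_2\le r_1$, this gives a smooth bundle over $M$. In scaled coordinates it is uniformly transverse to $M$ and has bounded first derivatives.

So, for a small fixed $c_1$, the points $p+hn$ with $n\in\mathcal N_p$ and $|n|<c_1$ form an embedded tube. Let $\Pi$ be its projection to $M$. The description by defining functions shows that
$$|n|\lesssim N+\epsilon^2\ \text{ in the tube},\qquad N\gtrsim1\ \text{ outside it}.\tag{18}$$

Let $\ell$ be the complex line tangent at $p$ to the slice $z_2=\text{const}$ of $C_\epsilon$. Let $u_1,u_2=Ju_1$ be an orthonormal basis of $\ell$, and let $u_3,u_4$ be the standard basis of the $z_2$-plane. For real linear maps $A$ and $B$ from these two planes to $\mathcal N_p$, put
$$\xi(A,B)=(u_1+\kappa Au_1)\wedge(u_2+\kappa Au_2)\wedge(u_3+\epsilon Bu_3)\wedge(u_4+\epsilon Bu_4).$$
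We use $X=(n,A,B)$ to describe the point $p+hn$ together with this plane. The pair $(p,T_pM)$ is $X_0=(0,A_0,B_0)$, where
$$|A_0|\lesssim\delta\epsilon^{2\alpha},\qquad|B_0|\lesssim\sqrt\delta.\tag{19}$$

In scaled coordinates, $\delta^3\xi(A,B)$ is a polynomial in $(A,B)$ with bounded coefficients. Thus a 4-form that is $O(\delta^3)$ in scaled coordinates, together with three derivatives along $\mathcal N_p$, defines a function of $X$ that is bounded in $C^3$.

### 6.2. The defect near the tangent planes of $M$

On a ball of small fixed radius about $X_0$, let
$$F(X)=\epsilon^{-2}\big(|\xi(A,B)|-\Phi_{p+hn}(\xi(A,B))\big).$$

**Lemma 6.** *If $c_0$ is small enough, the following hold.*

(a) *There is a change of the variable $A$, uniformly bounded in $C^3$ together with its inverse, after which $F$ has uniformly bounded third derivatives.*

(b) *$|F(X_0)|\lesssim\delta$ and $|\nabla F(X_0)|\lesssim\delta^\alpha$. If $\delta\ge\delta_0>0$, both are at most $C(\delta_0)\epsilon^{2\alpha}$.*

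*Proof.* In scaled coordinates, the forms $\chi^H,\chi^A,\chi^C$ and their symmetric images are sums of terms
$$\delta^3\big(a\,da'\wedge\Omega+aa'\,\Omega'\big).$$
Here $a,a'$ are real or imaginary parts of the $P_j/\delta$, and $\Omega,\Omega'$ have bounded derivatives of every order. This holds because $dz$ and $dv$ have scaled size $O(\sqrt\delta)$, and $\mathfrak a\asymp\delta$ near $p$.

For constant $\epsilon$, the contributions of these terms to $F$ are therefore bounded in $C^3$. They vanish to second order at $(p,T_pC_\epsilon)$, which is within $O(\sqrt\delta\,\epsilon^{2\alpha})$ of $X_0$. Replacing $\epsilon$ by $\bar\epsilon$ changes them by $O(\epsilon^2)$ in $C^3$. So they satisfy (a) and (b).

If $\delta$ is bounded below, the same argument applies to the terms $\chi^Q$. In that case the planes are graphs of maps $\epsilon L$ over the $z$-plane, with $L$ bounded. Up to a bounded normalizing factor,
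$$\epsilon^{-2}\big(|\xi|-\phi(\xi)\big)=D_0(L)+O(\epsilon^2)\quad\text{in }C^3,$$
where $D_0$ is a nonnegative quadratic form. It vanishes when the first component of $L$ is complex linear in $(z_1,z_2)$ and the second is complex linear in $(z_1,\bar z_2)$. The tangent planes of $C_\epsilon$ have this property. This proves the lemma when $\delta$ is bounded below.

If $\delta$ is smaller than a suitable fixed constant, then $f(r_2/\rho)=1$ and $f(r_1/\rho)=0$. The remaining part of $\epsilon^2F$ is
$$F_1(A,B)=|\xi|-\phi(\xi)+c_0'(e_q\wedge e_2)(\xi),\qquad q=dw_1-e^{i\theta_2}dw_2,$$
where $c_0'=Cc_0$. It is independent of $n$, and it is a smooth function of $(\kappa A,\epsilon B)$ that is even in $B$. So $\epsilon^{-2}(F_1(A,B)-F_1(A,0))$ is bounded in $C^3$ and vanishes to second order along $B=0$.

Split $A=A'+A''$ into complex linear and antilinear parts. Let $\xi'$ be the product of the first two factors of $\xi(A,B)$. Since $q(u_1)=0$, direct calculation gives
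$$\kappa^{-2}F_1(A,0)=\frac{4\,|(u_1+\kappa A'u_1)\wedge_{\mathbb C}A''u_1|^2}{|\xi'|+\omega_1(\xi')}-c_0'|q(A''u_1)|^2+c_0'|q(A'u_1)|^2.$$

The space $\mathcal N_p$ is uniformly transverse to $\ell$. So for small $c_0$, the first two terms form a uniformly positive definite quadratic form in $A''$, whose coefficients depend smoothly on $A$. Multiplying $A''$ by the square root of its matrix is a uniform change of variables. It makes $F_1(A,0)$ a quadratic polynomial, which proves (a).

Finally, by (19), the value and gradient of $\epsilon^{-2}F_1$ at $X_0$ are bounded by constant multiples of
$$|A_0|^2/\delta+|B_0|^2\lesssim\delta,\qquad|A_0|/\delta+|B_0|\lesssim\delta^\alpha.$$
This proves (b). ∎

Let $\delta_0>0$ be a small constant, to be fixed in §6.4, and put
$$E=E(p)=\begin{cases}\delta^\alpha,&\delta\le\delta_0,\\ \epsilon^\alpha,&\delta>\delta_0.\end{cases}$$
We work in a ball about the origin that is small depending on $\delta_0$. The implicit constants below are then independent of $\delta_0$.

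**Lemma 7.** *At each point $p+hn$ of the tube, every unit simple $\xi$ satisfies*
$$\Gamma\lesssim1+S,\qquad1-(e_2\wedge\omega_1)(\xi)\lesssim\epsilon^2(S+\delta).\tag{20}$$
*If $S$ is below a fixed small constant, then $\xi$ is a positive multiple of some $\xi(A,B)$, and*
$$E^{1/4}|X-X_0|^2\lesssim S+E.\tag{21}$$

*Proof.* In the tube, $\delta\asymp|v_1|^2+\epsilon^2$. We also have
$$|v_1||dv_1|_1\lesssim|dP_1|_1+\lambda,\qquad\epsilon\mu\lesssim1,\qquad\mu_1\lesssim|dv_1|_1+|dQ_1|_1.$$
Hence $\delta\mu_1^2\lesssim1+S$, and then $\mu_2^2\lesssim r_1^2\mu_1^2+G\lesssim\delta+S$. The definitions give $1-(e_2\wedge\omega_1)(\xi)\le\bar\epsilon^2\mu_2^2$. This proves (20).

Now let $S$ be small. Then $\xi'=\xi\llcorner e_2$ satisfies $\omega_1(\xi')\ge1-C\epsilon^2$. On the slice $z_2=\text{const}$, the covectors $\kappa\,dP_1$ and $\epsilon\,dQ_1$ have norms comparable to one and are uniformly independent. By (7), their restrictions to the plane of $\xi'$ are $O(\kappa\sqrt S)$. Their common kernel is within $O(\kappa(|n|+\epsilon^2))$ of $\ell$.

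It follows that $\xi$ has the stated form, with
$$|A|\lesssim\sqrt S+|n|+\epsilon^2,\qquad|B|^2\lesssim\epsilon^{-2}(1-|\xi'|)\lesssim S+\delta.$$
By (18), $|n|^2\lesssim\delta^{-\gamma}S+\epsilon^4$. If $\delta\le\delta_0$, then $\delta^\gamma=E^{1/4}$, and these bounds with (19) prove (21).

If $\delta>\delta_0$, then $|v_1|,|v_2|\ge c(\delta_0)$, and the plane of $\xi\llcorner e_1$ is the graph of $\epsilon B$. Applying (7) to $|dP_j|_2\le\sqrt S$ gives
$$|B-B_0|\le C(\delta_0)\big(\sqrt S+|n|+\epsilon^{2\alpha}\big).$$
Thus $|X-X_0|^2\le C(\delta_0)(S+\epsilon^{4\alpha})$, which implies (21) for small $\epsilon$. ∎

### 6.3. Removing the first-order error

Choose a local orthonormal frame of $\mathcal N$ with bounded scaled derivatives. Let $s^a$ be the corresponding unscaled fibre coordinates. On sections of the tube, the integral of $|\xi|-\Phi(\xi)$ has the form $\int_M L(p,s,\nabla s)\,\mathrm{vol}_M$.

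Along the zero section, define the 3-forms
$$\beta_a=\frac{\partial L}{\partial(\nabla s^a)}\,\lrcorner\,\mathrm{vol}_M.$$
Since $M$ is minimal and $\Phi$ is closed, the zero section is critical. Its Euler–Lagrange equation is
$$d\beta_a=\frac{\partial L}{\partial s^a}\,\mathrm{vol}_M.$$

We also need a primitive of $\Theta=L(p,0,0)\,\mathrm{vol}_M$. Let $\varphi_\tau(\zeta)=e^{-\tau/2}\zeta$, and let $-Y$ be the generator of this flow on $M$. Set
$$\beta_0=\int_0^\infty Y\lrcorner\,\varphi_\tau^*\Theta\;d\tau.$$
In the notation of §2,
$$\mathrm{vol}_M=\sqrt{(1+k_1)(1+k_2)\Lambda}\;e_1\wedge e_2.\tag{22}$$
The flow preserves $r_1/r_2$, and $e^g$ is nonincreasing along it up to a constant factor. So $\varphi_\tau^*\mathrm{vol}_M\lesssim e^{-4\tau}\mathrm{vol}_M$. Hence $\beta_0$ is continuous and $d\beta_0=\Theta$ weakly.

In scaled coordinates, $|Y|\lesssim\delta^{-1/2}$ and $|\mathrm{vol}_M|\asymp\delta^3$. Apply Lemma 6(b) along the flow line. It gives $|\beta_0|\lesssim\delta^3\epsilon^2\sqrt\delta$ in general, and $|\beta_0|\le C(\delta_0)\epsilon^{2+2\alpha}$ if $\delta>\delta_0$. Together with Lemma 6(b) at $p$, this shows that
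$$\beta_0,\quad d\beta_0,\quad h\beta_a,\quad h\,d\beta_a\quad\text{have scaled size }O(\delta^3\epsilon^2E).$$

Let $f_2$ be a fixed cutoff function of $|n|$, equal to one near zero and supported in $[0,c_1)$. Define
$$\psi=d\Big(f_2\Big(\Pi^*\beta_0+\sum_as^a\,\Pi^*\beta_a\Big)\Big),\qquad\Psi=\Phi+\psi.$$
This is independent of the frame. The form $\Psi$ is continuous and weakly closed on $\{z\ne0\}$.

Near $M$, the value of $\psi$ on a section is the first-order Taylor polynomial of $L$ in $(s,\nabla s)$. Therefore **$|\xi|-\Psi(\xi)$ and its first derivatives vanish at $X_0$**.

The form $\psi$ and its derivatives along $\mathcal N_p$ have scaled size $O(\delta^3\epsilon^2E)$. We claim that for every unit simple $\xi$,
$$|\psi(\xi)|\lesssim\epsilon^2E(1+S).\tag{23}$$

Each term of $\psi$ is a 1-form wedged with the pullback of a 3-form on $M$. Since $\Pi$ preserves $z_2$, each term contains $dz_2$ or $d\bar z_2$. Where $\mathcal N=\{dz=0\}$, each term contains at most one factor $dw$ or $d\bar w$. Elsewhere $h\asymp\delta$.

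Consider $\delta^3$ times one of the scaled coordinate monomials that occur. If it contains $e_2$, its value on $\xi$ is $O(\Gamma)$ by (8). Otherwise it contains exactly one of $dz_2,d\bar z_2$ and has Euclidean norm $O(\epsilon^{-1})$. Its value on $\xi$ is then $O\big(\epsilon^{-1}\sqrt{1-|\xi\llcorner e_2|}\big)$. In both cases (20) proves (23).

### 6.4. The comass of $\Psi$

Outside the tube, $\Psi=\Phi$ has comass at most one, by §5 and (18). In the tube, (17), (20) and (23) give
$$1-\Psi(\xi)\ge\epsilon^2(cS-CE),\tag{24}$$
once $E$ is small. Here we used $\epsilon\le E$.

Use the coordinates of Lemma 6(a), translated so that $X_0=0$. Put
$$H(X)=\epsilon^{-2}\big(|\xi(A,B)|-\Psi_{p+hn}(\xi(A,B))\big).$$
On a ball of fixed radius, §6.3, Lemma 6(a), (21) and (24) give
$$H(0)=0,\qquad\nabla H(0)=0,\qquad|\nabla^3H|\le C,\qquad H(X)\ge cE^{1/4}|X|^2-CE.$$

Let $H_2$ be the quadratic Taylor polynomial of $H$. On the sphere $|X|=E^{1/3}$ we obtain $H_2\ge cE^{11/12}-CE$. For small $E$, homogeneity gives $H_2(X)\ge\frac c2E^{1/4}|X|^2$ for all $X$. Hence
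$$H(X)\ge\big(\tfrac c2E^{1/4}-CE^{1/3}\big)|X|^2\ge0\qquad\text{for }|X|\le E^{1/3}.\tag{25}$$

Suppose that $\Psi(\xi)>1$ for a unit simple $\xi$ at some point of the tube. Then $S\lesssim E$ by (24), so $|X|\lesssim E^{3/8}$ by (21). For small $E$ this contradicts (25).

We make $E$ uniformly small by first choosing $\delta_0$ and then shrinking the ball about the origin. We have proved the following.

**Proposition 8.** *For some $R>0$, the form $\Psi$ is continuous and weakly closed on $B_{2R}\setminus\{z=0\}$, has comass at most one, and restricts to the volume form of $M$.*

## 7. Proof of Theorem 1

By (22), the mass of $M\cap B_r$ is $O(r^4)$. A radial cutoff shows that $T$ has no boundary at the origin. By (2), $M$ is transverse to small spheres about the origin, so $T$ is an integral current.

The form $\Psi$ is bounded and $\{z=0\}$ has codimension four. So $\Psi$ is weakly closed on all of $B_{2R}$. Its mollifications $\Psi_j$ are smooth and closed near $\overline B_R$, have comass at most one, and converge to $\Psi$ at every point of $M\cap B_R$. If $T'$ is an integral current in $\overline B_R$ with $\partial T'=\partial T$, then
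$$\mathbf M(T)=\lim_jT(\Psi_j)=\lim_jT'(\Psi_j)\le\mathbf M(T').$$
Nearest-point projection onto $\overline B_R$ extends this to all competitors in $\mathbb R^8$. This proves assertion 1.

On $M$ we have $|w|\lesssim|z|\,\big|\log|z|\big|^{-1/2}$, and the projection to the $z$-plane has degree two. By the constancy theorem, every tangent cone at the origin is $2[\![\{w=0\}]\!]$. The current has multiplicity one on $M$ and density two at the origin, so the origin is singular. This proves assertion 2.

For $\pi_0=\{w=0\}$, formula (22) gives
$$r^{-4}\int_{B_r}|\vec T-\vec\pi_0|^2\,d\|T\|\lesssim r^{-4}\int_{|z|<r}(k_1+k_2)\lesssim|\log r|^{-1}.$$
Conversely, where $r_1\asymp r_2\asymp r$, the two sheets $(z,\pm w)$ of $M$ have opposite slopes of size comparable to $|\log r|^{-1/2}$. Any fixed plane differs from one of their two tangent planes by at least a constant times this amount. Therefore $\mathbf E(T,r)\asymp|\log r|^{-1}$.

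By [5], the singularity degree is at least one, and a degree greater than one would force power decay. So the degree is exactly one. ∎
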